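# Learning Long-Range Quantum Hamiltonians at Any Constant Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show how to learn the interactions of a $k$-local Hamiltonian on $n$ qubits from $O(\log n)$ copies of its Gibbs state, at any constant temperature and to any constant accuracy. The only assumption is that the terms acting on each qubit have bounded total strength. The terms are unknown, and every qubit may interact with all others. The algorithm uses non-adaptive single-qubit measurements and runs in time $n^{O(k)}$, with an exponent independent of the temperature.

With adaptive measurements we learn all coefficients to $\ell_2$ error $\epsilon$ in polynomial time from $n^{O(k)}/\epsilon^2$ copies. For summable power-law interactions on a lattice, $\mathrm{poly}(1/\epsilon)\log n$ copies give $\ell_\infty$ error $\epsilon$. To our knowledge, all earlier polynomial-time algorithms for non-commuting Hamiltonians at low temperature require bounded degree.

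## 1 Introduction

A quantum system with Hamiltonian $H$, in equilibrium at inverse temperature $\beta$, is described by the Gibbs state $\rho=e^{-\beta H}/\operatorname{tr}e^{-\beta H}$. Hamiltonian learning is the task of recovering $H$ from copies of $\rho$. It arises when one fits a model to a material or verifies a quantum simulator. Copies are costly, so one wants their number to grow slowly with the size of the system. Two bodies of work address this problem:

- *Graphical models.* For diagonal $H$ the task is to learn a Markov random field. Bresler [Bre15] learned bounded-degree Ising models efficiently from $O(\log n)$ samples at any temperature. Klivans and Meka [KM17] handled $k$-body terms and needed only a bound on the total weight at each vertex.
- *Quantum Hamiltonian learning.* For non-commuting terms, polynomial sample bounds were proved in [AAKS21]. Polynomial time was reached at high temperature in [HKT22], and at every constant temperature in [BLMT24]. Later work reduced the number of copies [CAN25, Yan26], treated metastable states [WYC26], and allowed unknown terms [LTW26, Ber26].

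We absorb $\beta$ into $H$ and write $H=\sum_P H_PP$, where $P$ ranges over Pauli strings acting on at most $k$ qubits. We assume only that
$$\sum_{P\ni j}|H_P|\le g\qquad\text{for every qubit } j.\tag{1}$$
Here $k$ and $g$ are arbitrary constants, and low temperature corresponds to large $g$. The table lists representative bounds for accuracy $\epsilon$.

| Reference | Interactions | Terms | Temperature | Copies | Time |
|---|---|---|---|---|---|
| [HKT22] | bounded degree | known | high | $O(\epsilon^{-2}\log n)$ | $\tilde O(n/\epsilon^2)$ |
| [BLMT24] | bounded degree | known | any | $\mathrm{poly}(n/\epsilon)$ | $\mathrm{poly}(n/\epsilon)$ |
| [CAN25] | finite range, lattice | known | any | $\tilde O(\epsilon^{-2})\log n$ | $\tilde O(n/\epsilon^2)$ |
| [CAN25] | bounded degree | known | any | $e^{\mathrm{poly}(1/\epsilon)}\log n$ | $e^{\mathrm{poly}(1/\epsilon)}\,n\log n$ |
| [LTW26] | bounded degree | unknown | high | $O(\epsilon^{-2}\log n)$ | $\tilde O(n^k/\epsilon^2)$ |
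| Theorem 6.2 | only (1) | unknown | any | $e^{\mathrm{poly}(1/\epsilon)}\log n$ | $e^{\mathrm{poly}(1/\epsilon)}\,n^{O(k)}$ |
| Theorem 7.2 | only (1) | unknown | any | $n^{O(k)}\epsilon^{-2}$ | $n^{O(k)}\tilde O(\epsilon^{-2})$ |
| Theorem 7.3 | power law, known lattice | unknown | any | $\mathrm{poly}(1/\epsilon)\log n$ | $\mathrm{poly}(1/\epsilon)\,n\log n$ |

The earlier results allow each qubit only a constant number of interactions. This excludes power-law and mean-field models. Chen, Anshu and Nguyen [CAN25] asked whether near-optimal learning is possible beyond lattices, singling out power-law decay and particles that interact with extensively many others. Known results without a degree bound do not give polynomial time. They concern the random SYK model [AACH26], which falls outside (1), or learn the state instead of the Hamiltonian [BCE+26].

Unknown terms cause a further difficulty at low temperature. Bergamaschi [Ber26] learns lattice Hamiltonians with unknown connectivity, but in time $n^{\mathrm{poly}(\beta)}$. In the classical case the exponent of $n$ does not depend on the temperature.

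**Our results.** We show that every Hamiltonian satisfying (1) can be learned in polynomial time.

Our main result, Theorem 6.2, uses $O(\log n)$ copies and $n^{O(k)}$ time for fixed $\epsilon$. As in [KM17], it recovers the coefficient of every *maximal* term, meaning one that no other term extends. This includes all $k$-body terms, and it determines the interaction graph when the nonzero maximal coefficients exceed $2\epsilon$ in magnitude. Other coefficients can require $\Omega(n)$ copies. Theorems 7.2 and 7.3 recover all coefficients, with polynomial dependence on $1/\epsilon$.

At least $\Omega(\epsilon^{-2}\log n)$ copies are necessary (Remark 6.3). So the sample bounds of Theorems 6.2 and 7.3 are optimal in $n$, and that of Theorem 7.2 is optimal in $\epsilon$. We do not attain both optima at once, and that part of the question of [CAN25] remains open.

**Our techniques.** The algorithm repeatedly improves a guess $K$. From $K$ and a qubit $q$ we build a linear functional whose coefficients are expectation values in $\rho$. Its value on $H-K$ is positive, up to a small error, unless $K$ is already correct at $q$. It therefore gives a direction in which to move $K$. Without a degree bound, the iteration cannot be restricted to a small known neighborhood of $q$, and it takes $\mathrm{poly}(n)$ rounds. Fresh copies in each round would cost $\mathrm{poly}(n)$ copies in total.

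We avoid this cost with the idea behind the sparse Fourier transform of Indyk and Kapralov [IK14]. They sample once and reuse the samples in every round. The iterates then depend on the samples, but they are kept inside a set fixed in advance, and one good event gives a deterministic error bound over that whole set. Their set consists of the signals supported on the heavy coordinates, and thresholding keeps the iterates inside it. Ours is the polytope (1), and we use projection. Our good event is that all Pauli strings of constant weight are estimated accurately.

Two further ingredients replace the degree bound. The first is that a low-weight operator controls all of its partial derivatives in the norm given by $\rho$ (Lemma 5.2). The second is that our functional can be cut off at evolution time $O(\log(1/\epsilon))$, even when operators spread faster than its kernel decays (Lemma 5.3).

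Several tools come from earlier work. Filtered operators and their imaginary-time shifts are used in [CKG23, CAN25]. The positivity in Lemma 5.3 is a form of the entropy production identity of [BCV25], and is closely related to the stationarity test of [Ber26] and the inequalities used in [AFFS24]. Yang [Yan26] combines the stationarity test with projected gradient steps on lattices. At high temperature, [HKT22, LTW26] also iterate on a fixed set of measurements. Lemma 2.1(2) is a multi-commutator Lieb–Robinson bound (compare [BP17]), and the stepwise Taylor expansion in the appendix follows [Kuw16].

**Organization.** Section 2 fixes notation. Section 3 constructs the filter and the functional, and Section 4 presents the algorithm. Section 5 proves the main lemmas, which Section 6 combines. Section 7 treats high precision. Routine proofs are deferred to Appendix A.

## 2 Preliminaries

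Assume $k\ge2$, $g\ge1$ and $\epsilon,\delta\in(0,1/2)$. The letters $C,c$ denote positive constants that depend only on $k,g$ and may change between occurrences. The constant in $n^{O(k)}$ is absolute. Classical running times count arithmetic operations.

We identify a Pauli string $P$ with its support when writing $j\in P$. Its weight is $|P|$ and its factor on qubit $j$ is $P_j$. Let $\mathcal P$ be the set of non-identity strings of weight at most $k$, and let $m=|\mathcal P|$. An operator $X=\sum_PX_PP$ is *$k$-local* if all its strings have weight at most $k$. We write $|X|_1$, $|X|_2$ and $X\cdot X'$ for the norms and inner product of coefficient vectors, and set
$$|X|_{\rm loc}=\max_j\sum_{P\ni j}|X_P|.$$
Let $\mathcal K$ be the polytope of real combinations $K$ of $\mathcal P$ with $|K|_{\rm loc}\le g$. Throughout, $H\in\mathcal K$ and $\rho=e^{-H}/\operatorname{tr}e^{-H}$.

The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. Let $\|X\|_\rho=\|X\rho^{1/2}\|_F$. Then $\|YX\|_\rho\le\|Y\|\|X\|_\rho$ and $|\operatorname{tr}\rho X|\le\|X\|_\rho\le\|X\|$.

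**Derivatives.** We say that $P$ *extends* $R$, written $P\succeq R$, if $P_j=R_j$ for all $j\in R$. In that case $PR$ is $P$ with the factors of $R$ removed. Define
$$\partial_RX=\sum_{P\succeq R}X_P\,PR,\qquad \mathrm{err}_q(X)=\max_{R\ni q}\|\partial_RX\|_\rho .$$
The *effective coupling* of $R\in\mathcal P$ is $\theta_R=\operatorname{tr}(\rho\,\partial_RH)$. If no nonzero term of $H$ other than $R$ extends $R$, then $\theta_R=H_R$.

**Influences.** Let $E_j$ average an operator over conjugation by the four Paulis on qubit $j$. Put $\Delta_j=\mathrm{id}-E_j$ and $\Delta_S=\prod_{j\in S}\Delta_j$, and define
$$\|Y\|_*=\sum_{|S|\le k}\|\Delta_SY\|.$$
The sum includes $S=\emptyset$. A Pauli string $Q$ has $\|Q\|_*\le2^{|Q|}$. Since $[P_l,Y]=[P_l,\Delta_lY]$,
$$\|[P,Y]\|\le2\sum_{l\in P}\|\Delta_lY\|.\tag{2}$$

For $K\in\mathcal K$ and complex $z$, let $\alpha_z(Y)=e^{izK}Ye^{-izK}$. Set $v=2k4^kg$ and $t_0=1/(gk2^{k+3})$.

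**Lemma 2.1.** Let $K\in\mathcal K$, let $V,V'$ be $k$-local, and let $Y$ be any operator.

1. $\|[V,Y]\|\le2|V|_{\rm loc}\|Y\|_*$ and $\|[V',[V,Y]]\|\le C|V'|_{\rm loc}|V|_{\rm loc}\|Y\|_*$.
2. $\|\alpha_t(Y)\|_*\le e^{v|t|}\|Y\|_*$ for real $t$.
3. Let $Q$ be a string of weight at most $a$, where $a\geq 1$ is an integer, and let $|z|\le t_0$. The term of order $p$ in the Taylor series of $\alpha_z(Q)$ consists of strings of weight at most $a+pk$. Its $|\cdot|_1$ norm is at most $2^{a-(k+1)p}$, and its $\|\cdot\|_*$ norm is at most $4^a2^{-p}$.

The proof is in Appendix A.

## 3 Filter construction and properties

The norm of $\alpha_{i/2}(Q)$ may grow with $n$. We prevent this by removing high frequencies. For a bandwidth $b\ge1$, let
$$G(s)=e^{-s^2}\,\frac{\sin(bs)}{\pi s}.$$
This function is entire. Since $|\sin(bz)/z|\le be^{b|\operatorname{Im}z|}$,
$$|G(s+iy)|\le e^{b}e^{-s^2}\qquad(s\in\mathbb R,\ |y|\le1/2).\tag{3}$$
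For $K\in\mathcal K$ and a string $Q$ of weight at most $k$, the *filtered operator* is $B=\int G(s)\alpha_s(Q)\,ds$. We write
$$B(z)=\alpha_z(B)=\int G(s-z)\,\alpha_s(Q)\,ds.\tag{4}$$
The two expressions are entire and agree for real $z$. Also $B(z)^\dagger=B(\bar z)$.

**Lemma 3.1.** The filtered operator satisfies:

1. $\|B(z)\|\le2e^b$ and $\|B(z)\|_*\le Ce^{b+v|\operatorname{Re}z|}$ whenever $|\operatorname{Im}z|\le1/2$.
2. $\|B-Q\|_*\le Ce^{-t_0b}$.

We next define the functional. Let $w(z)=1/\cosh(\pi(z+i/4))$. We have $|\cosh(x+iy)|^2=\cosh^2x-\sin^2y$ and $\operatorname{Re}\cosh(x+iy)=\cosh x\cos y$. Hence on the strip $-1/2\le\operatorname{Im}z\le0$, with $t=\operatorname{Re}z$,
$$\operatorname{Re}w(z)\ge\frac1{\sqrt2\cosh\pi t},\qquad|w(z)|\le\frac{\sqrt2}{\cosh\pi t}.\tag{5}$$
Let $A$ be a single-qubit Pauli, let $B$ be its filtered version under $K$, and let $T\ge1$. Define
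$$\mathcal T_{K,A}(V)=\int_{-T}^{T}\Big(w(t)\,B(t)\,[V,B(t)]-w(t-\tfrac i2)\,[V,B(t-\tfrac i2)]\,B(t+\tfrac i2)\Big)dt,$$
$$\ell_{K,A}(V)=\operatorname{Re}\operatorname{tr}\big(\rho\,\mathcal T_{K,A}(V)\big).$$
The functional $\ell_{K,A}$ is real-linear, and $|\ell_{K,A}(P)|\le Ce^{2b}$ for every string $P$.

We access $\rho$ through random Pauli measurements [HKP20]. Each qubit of each of $N$ copies is measured in an independent, uniformly random Pauli basis. For a string $Q$, a copy contributes $3^{|Q|}$ times the product of the outcomes on $Q$ if the bases there match $Q$, and zero otherwise. Let $\widehat E(Q)$ be the average contribution, and extend $\widehat E$ linearly.

Call the data *$W$-accurate* if $|\widehat E(Q)-\operatorname{tr}\rho Q|\le2^{-W}$ for all strings of weight at most $W$. The contributions are unbiased and bounded by $3^W$. By Hoeffding's inequality and a union bound, the data are $W$-accurate with probability at least $1-\delta/2$ for some
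$$N=O\big(36^W\,W\log(n/\delta)\big).\tag{6}$$
This one event makes the data usable for every guess.

**Lemma 3.2.** For $\tau\in(0,1/2)$ there is $W\le(e^{b+T}/\tau)^C$ with the following property. If the data are $W$-accurate, then for **every** $K\in\mathcal K$ and every $A$ there is $\hat u\in\mathbb R^{\mathcal P}$ such that
$$|\hat u\cdot V-\ell_{K,A}(V)|\le\tau\qquad\text{for all }V\in2\mathcal K.$$
Each coordinate of $\hat u$ is the mean of a random variable bounded by $e^{CW}$. This variable can be sampled from $K$ and the data in time $n^{O(k)}\mathrm{poly}(W)N$.

Both lemmas are proved in Appendix A.

## 4 The algorithm

The parameters are
$$b=C_1\log(1/\epsilon),\qquad\tau=\epsilon^{C_2},\qquad T=C_3\log(1/\epsilon),\tag{7}$$
where $C_1,C_2,C_3$ are sufficiently large constants chosen in this order. For a qubit $q$, let $\ell_{K,q}$ be the sum of $\ell_{K,A}$ over the three Paulis $A$ on $q$.

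> **Algorithm 1: LearnHamiltonian**
>
> 1. Take $W$ from Lemma 3.2, enlarged if needed so that $W\ge k$ and $g2^{-W}\le\epsilon/2$.
> 2. Measure $N$ copies of $\rho$, with $N$ as in (6). *No other step uses $\rho$.*
> 3. For each qubit $q$, set $K^{(q)}\leftarrow\text{FitQubit}(q,\mathcal K,Ce^{2b}\sqrt m)$.
> 4. For each $R\in\mathcal P$, pick any $q\in R$ and output $\hat\theta_R=\widehat E(\partial_RK^{(q)})$.

> **Algorithm 2: FitQubit$(q,\mathcal K',L)$**
>
> 1. Set $J\leftarrow\lceil L^4/\tau^2\rceil$ and $K_1\leftarrow0$.
> 2. For $r=1,\dots,J$:
>    - compute an estimate $u_r$ of the vector $(\ell_{K_r,q}(P))_P$;
>    - let $K_{r+1}$ be the Euclidean projection of $K_r+u_r/\sqrt J$ onto $\mathcal K'$.
> 3. Return $\frac1J\sum_{r=1}^JK_r$.

In Algorithm 1, $u_r$ is obtained by averaging samples of the random variables from Lemma 3.2. This needs new random bits but no new copies.

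The analysis runs as follows. The steps are those of online gradient ascent [Zin03], so the average of $u_r\cdot(H-K_r)$ is small whatever the vectors $u_r$ are. Because $K_r$ stays in $\mathcal K$, Lemma 3.2 identifies this quantity with $\ell_{K_r,q}(H-K_r)$, although $K_r$ was computed from the same data. It remains to show that this value is small only when $\mathrm{err}_q(H-K_r)$ is small. We never need the run for $q$ to be accurate at other qubits.

## 5 Local errors and main technical lemmas

We first relate $\mathrm{err}_q$ to commutators. The obstacle is that $\|\cdot\|_\rho$ behaves well only under multiplication from the left. The next lemma moves a right factor to the left.

**Lemma 5.1.** For $k$-local $X$ and any $Y$,
$$\|XY\|_\rho\le6^k\|Y\|_*\max_R\|\partial_RX\|_\rho,\qquad\|[X,Y]\|_\rho\le6^k\|Y\|_*\max_{R\ne I}\|\partial_RX\|_\rho.$$

*Proof.* Let $\mathrm{ad}_R$ be the composition of the maps $[R_j,\cdot\,]$ over $j\in R$. Left multiplication by $P_j$ equals right multiplication by $P_j$ plus $[P_j,\cdot\,]$, and these maps commute for different $j$. Expanding the product over $j\in P$ gives $PY=\sum_{R\preceq P}\mathrm{ad}_R(Y)\,PR$. Hence
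$$XY=\sum_{|R|\le k}\mathrm{ad}_R(Y)\,\partial_RX,$$
where the term $R=I$ is $YX$. If $R$ has support $S$, then $\|\mathrm{ad}_R(Y)\|=\|\mathrm{ad}_R(\Delta_SY)\|\le2^k\|\Delta_SY\|$. At most $3^k$ strings have support $S$, and both bounds follow. ∎

**Lemma 5.2.** For $k$-local $X$ one has $\max_R\|\partial_RX\|_\rho\le C\|X\|_\rho$. Moreover,
$$\mathrm{err}_q(X)\le C\max_{A\text{ on }q}\|[X,A]\|_\rho.\tag{8}$$

*Proof.* Let $M=\max_R\|\partial_RX\|_\rho$. The operator $\partial_RX$ is the average of $QRXQ$ over all strings $Q$ supported in $R$. So $M\le\max_{|Q|\le k}\|XQ\|_\rho$.

Fix such a $Q$, and let $B$ be its filtered version under the true Hamiltonian $H$. By Lemma 3.1(2) we can choose a constant bandwidth $b_0$ with $6^k\|Q-B\|_*\le1/2$. Lemma 5.1 then gives $\|X(Q-B)\|_\rho\le M/2$. Since $B\rho^{1/2}=\rho^{1/2}B(-i/2)$, we also have $\|XB\|_\rho\le2e^{b_0}\|X\|_\rho$. Thus $M\le M/2+2e^{b_0}\|X\|_\rho$, which proves the first claim.

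For the second, let $R\ni q$, and let $A,A'$ be the two Paulis on $q$ other than $R_q$. Let $R'$ be $R$ with $R_q$ replaced by $A'$. Then $\partial_{R'}[X,A]=\pm2i\,\partial_RX$. Apply the first claim to the $k$-local operator $[X,A]$. ∎

We now show that the functional detects these commutators.

**Lemma 5.3.** Let $K\in\mathcal K$ and $D=H-K$. Let $B$ be the filtered version of a single-qubit Pauli $A$ under $K$. Then

1. $\displaystyle\ell_{K,A}(D)\ge c\,e^{-2b}\,\frac{\|[D,B]\|_\rho^4}{|D|_{\rm loc}^2}-Ce^{2b-T}$, where the fraction is read as zero if $D=0$.
2. $|\ell_{K,A}(P)|\le Ce^{2b}\big(\|D\|+e^{-T}\big)$ for every string $P$.

*Proof.* Consider the entire functions
$$\Psi(z)=\rho^{iz}B(z)\rho^{1/2-iz},\qquad\Phi_V(z)=-i\rho^{iz}[V,B(z)]\rho^{1/2-iz}.$$
Since $B'(z)=i[K,B(z)]$ and $\log\rho+H$ is a scalar, we have $\Psi'=\Phi_D$. On the strip $-1/2\le\operatorname{Im}z\le0$, Hölder's inequality for Schatten norms gives
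$$\|\rho^{iz}X\rho^{1/2-iz}\|_F\le\|X\|.\tag{9}$$
In particular $\|\Psi\|_F\le2e^b$ on the whole strip.

Let $\Omega$ be the part of the strip with $|\operatorname{Re}z|\le T$, and put $F=w\operatorname{tr}(\Psi^\dagger\Phi_V)$. On the horizontal sides of $\Omega$,
$$F(t)=-i\,w(t)\operatorname{tr}\big(\rho B(t)[V,B(t)]\big),$$
$$F(t-\tfrac i2)=-i\,w(t-\tfrac i2)\operatorname{tr}\big(\rho[V,B(t-\tfrac i2)]B(t+\tfrac i2)\big).$$
These sides therefore contribute $i\operatorname{tr}\rho\,\mathcal T_{K,A}(V)$ to the counterclockwise integral $\oint F\,dz$. The functions $w$ and $\Phi_V$ are holomorphic and $\Psi^\dagger$ is antiholomorphic, so $\partial F/\partial\bar z=w\operatorname{tr}(\Psi'^\dagger\Phi_V)$. Green's formula $\oint F\,dz=2i\iint\partial F/\partial\bar z$ and (5) give
$$\Big|\ell_{K,A}(V)-2\operatorname{Re}\iint_\Omega w\operatorname{tr}(\Psi'^\dagger\Phi_V)\Big|\le Ce^{b-\pi T}\sum_\pm\int_0^{1/2}\|\Phi_V(\pm T-iy)\|_F\,dy.\tag{10}$$
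For $V=P$ we have $\|\Phi_P\|_F\le4e^b$ and $\|\Psi'\|_F\le4e^b\|D\|$. This proves (2).

Now take $V=D\neq 0$. We first bound the right side of (10). By (9) and Lemmas 2.1(1) and 3.1(1),
$$\|\Psi'(\pm T-iy)\|_F\le Ce^{b+vT}.$$
This alone is too weak, since $v>\pi$. However, $\Psi$ is bounded on the strip, so Cauchy's estimate also gives
$$\|\Psi'(\pm T-iy)\|_F\le\frac{2e^b}{\min(y,1/2-y)}.$$
Use the first bound within distance $e^{-vT}$ of the endpoints and the second elsewhere. The integral over $y$ is then at most $Ce^b(1+T)$. So the right side of (10) is at most $Ce^{2b-T}$.

It remains to bound $2\iint_\Omega\operatorname{Re}w\,\|\Psi'\|_F^2$ from below. Its integrand is nonnegative by (5). Let $\phi=\|\Psi'(0)\|_F=\|[D,B]\|_\rho$. For $z\in\Omega$ with $|z|\le1/4$, differentiating once more and using (9) gives
$$\|\Psi''(z)\|_F\le\|[H,[D,B(z)]]\|+\|[D,B'(z)]\|\le\Gamma,\qquad\Gamma=Ce^b|D|_{\rm loc}.$$
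Here we used Lemmas 2.1(1) and 3.1(1), with Cauchy's estimate for $\|B'(z)\|_*$. The same lemmas let us enlarge $C$ so that $\Gamma\ge2\phi$.

On the half-disc of radius $\phi/(2\Gamma)\le1/4$ around $0$ in $\Omega$, we now have $\|\Psi'\|_F\ge\phi/2$ and $\operatorname{Re}w\ge1/2$. This half-disc contributes at least $\pi\phi^4/(32\Gamma^2)$, which proves (1). ∎

## 6 Main result

We first analyze one call to FitQubit. We allow a target $H'$ different from $H$, for use in Section 7.

**Lemma 6.1.** Take the parameters (7). Let $\mathcal K'\subseteq\mathcal K$ be closed and convex, with $0,H'\in\mathcal K'$ and $|H'|_2\le L$. Suppose that in every round $|u_r|_2\le L$ and
$$u_r\cdot(H'-K_r)\ge\ell_{K_r,q}(H-K_r)-6\tau.\tag{11}$$
Then the output $\bar K$ of FitQubit$(q,\mathcal K',L)$ satisfies $\mathrm{err}_q(H-\bar K)\le\epsilon/2$.

*Proof.* Projection onto $\mathcal K'$ does not increase the distance to $H'$, so
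$$|H'-K_{r+1}|_2^2\le|H'-K_r|_2^2-\frac2{\sqrt J}\,u_r\cdot(H'-K_r)+\frac{L^2}J.$$
Summing over $r$ shows that the average of $u_r\cdot(H'-K_r)$ is at most $L^2/\sqrt J\le\tau$. Put $D_r=H-K_r$. By (11), the average of $\ell_{K_r,q}(D_r)$ is at most $7\tau$.

Let $\phi_r$ be the maximum of $\|[D_r,B]\|_\rho$ over the three Paulis on $q$, filtered under $K_r$. Choose $C_3$ so that the error term in Lemma 5.3(1) is at most $\tau$. Since $|D_r|_{\rm loc}\le2g$, that lemma bounds the average of $\phi_r^4$ by $Ce^{2b}\tau$.

By (8) and Lemmas 2.1(1) and 3.1(2), we have $\mathrm{err}_q(D_r)\le C\phi_r+Ce^{-t_0b}$. As $\mathrm{err}_q$ is a seminorm, Jensen's inequality gives
$$\mathrm{err}_q(H-\bar K)\le C(e^{2b}\tau)^{1/4}+Ce^{-t_0b}.$$
The choice of $C_1$ makes the second term at most $\epsilon/4$. The choice of $C_2$ then does the same for the first. ∎

**Theorem 6.2.** Let $H$ be any $k$-local Hamiltonian satisfying (1). With probability at least $1-\delta$, Algorithm 1 returns estimates with
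$$|\hat\theta_R-\theta_R|\le\epsilon\qquad\text{for all }R\in\mathcal P.$$
In particular $|\hat\theta_R-H_R|\le\epsilon$ whenever no other term of $H$ extends $R$. The algorithm makes non-adaptive single-qubit measurements on $\exp(\epsilon^{-C})\log(n/\delta)$ copies. Its classical running time is $n^{O(k)}\exp(\epsilon^{-C})\log^2(1/\delta)$.

*Proof.* By (7) we have $W\le\epsilon^{-C}$, so (6) gives the number of copies. Condition on the data being $W$-accurate.

Every iterate lies in $\mathcal K$, so Lemma 3.2 applies in every round of every call. For each of the three Paulis on $q$, estimate every coordinate of $\hat u$ to within $\tau/(2gn)$, and let $u_r$ be the sum of the three estimates. By Hoeffding's inequality, $n^{O(1)}e^{CW}\tau^{-O(1)}\log(1/\delta)$ samples per coordinate make all estimates in the algorithm succeed with probability at least $1-\delta/2$.

Since $H-K_r\in2\mathcal K$ and $|H-K_r|_1\le2gn$, condition (11) holds with $H'=H$. Taking $V=P$ in Lemma 3.2 shows that the coordinates of $u_r$ are at most $Ce^{2b}$ in magnitude. Also $|H|_2\le g\sqrt n$. So $L=Ce^{2b}\sqrt m$ is admissible, and Lemma 6.1 gives $\mathrm{err}_q(H-K^{(q)})\le\epsilon/2$ for every $q$. For $q\in R$,
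$$|\hat\theta_R-\theta_R|\le2^{-W}|\partial_RK^{(q)}|_1+\|\partial_R(K^{(q)}-H)\|_\rho\le g2^{-W}+\epsilon/2\le\epsilon.$$

There are $nJ=n^{O(k)}\epsilon^{-C}$ rounds in total. Each consists of the sampling above and one convex quadratic program of size $n^{O(k)}$. This gives the running time. ∎

Suppose that all nonzero maximal coefficients exceed $2\epsilon$ in magnitude. Then two qubits share a term of $H$ exactly when both lie in some $R$ with $|\hat\theta_R|>\epsilon$. Indeed, every term is extended by a maximal one, and $\theta_R=0$ if no term extends $R$. Thus the interaction graph is recovered.

**Remark 6.3.** Two diagonal examples show what cannot be improved.

First, let $H=3\epsilon Z_{2j-1}Z_{2j}$ for an unknown $j$. Each copy has relative entropy $O(\epsilon^2)$ to the uniform distribution. By Fano's inequality, finding $j$ takes $\Omega(\epsilon^{-2}\log n)$ copies; see also [HKT22].

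Second, let $H_0=\sum_{j\ge2}Z_j$ and $D=\frac1{n-1}Z_1\sum_{j\ge2}(Z_j+\tanh1)$. In the Gibbs state of $H_0$, the bounded variable $D$ has mean zero and variance $O(1/n)$. The relative entropy between the Gibbs states of $H_0$ and $H_0+D$ is therefore $\log\mathbf Ee^{-D}=O(1/n)$. The two coefficients of $Z_1$ differ by $\tanh1$, so estimating this non-maximal coefficient takes $\Omega(n)$ copies.

## 7 Higher precision

The exponential dependence on $1/\epsilon$ comes only from Lemma 3.2. We can instead measure the functional directly. We use the simulation theorem of [BCC+15]: if $K$ is a sum of $m'$ Pauli strings with bounded coefficients and weights, then $e^{isK}$ can be implemented to error $\xi$ with $\mathrm{poly}(m',|s|,\log(1/\xi))$ gates.

**Lemma 7.1.** Suppose $K\in\mathcal K$, $A$ and $P$ act within a set $\Lambda$ of qubits, and let $\xi\in(0,1/2)$. Then $\ell_{K,A}(P)$ can be estimated to within $\xi$, with probability $1-\delta$, from $Ce^{4b}\xi^{-2}\log(1/\delta)$ copies. Each copy is processed by $\mathrm{poly}(|\Lambda|^k,T,b,\log(1/\xi))$ gates acting on $\Lambda$ and ancillas.

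*Proof.* Substitute (4) into $\mathcal T_{K,A}(P)$. By (3) and (5), the result is an integral, of total weight at most $Ce^{2b}$, of products of the unitaries $P$, $\alpha_s(A)$ and $\alpha_{s'}(A)$. Discarding times beyond $T+C(b+\log(1/\xi))$ changes it by at most $\xi/3$. Sample one product according to its weight and apply the Hadamard test, simulating accurately enough to add bias at most $\xi/3$. Hoeffding's inequality completes the proof. ∎

### 7.1 All coefficients in polynomial time

**Theorem 7.2.** Let $H$ be any $k$-local Hamiltonian satisfying (1). There is a quantum algorithm that, with probability at least $1-\delta$, outputs $K$ with $|H-K|_2\le\epsilon$. It uses $Cn^{O(k)}\epsilon^{-2}\log(1/\delta)$ copies. Its running time obeys the same bound up to a factor $\mathrm{polylog}(1/\epsilon)$.

*Proof.* For $K\in\mathcal K$ let $D=H-K$ and $M=\max_q\mathrm{err}_q(D)$. Let $\phi$ be the maximum of $\|[D,B]\|_\rho$ over all $3n$ filtered single-qubit Paulis. By (8) and Lemmas 5.1 and 3.1(2),
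$$M\le C\phi+Ce^{-t_0b}M.$$
We fix a constant $b$ for which this implies $M\le C\phi$. Inclusion–exclusion gives
$$D_P\,I=\sum_{R\succeq P}(-1)^{|R|-|P|}\,RP\,\partial_RD,$$
so $|D_P|\le mM$. Hence $|D|_2\le Cm^{3/2}\phi$. Also $|D|_{\rm loc}$ and $\|D\|$ are at most $\sqrt m\,|D|_2$.

Let $u$ estimate the vector $(\sum_q\ell_{K,q}(P))_P$ with $\ell_2$ error at most $\xi$, and take $T=C\log(m/\xi)$. Put $\mu=cm^{-7}\le1$ and $L=Cm^2$. Summing Lemma 5.3 over all $A$ gives
$$u\cdot D\ge\mu|D|_2^2-\xi^2-\xi|D|_2\ge\frac\mu2|D|_2^2-\frac{2\xi^2}\mu,\qquad|u|_2\le L|D|_2+2\xi.$$
Let $\eta=\mu/(4L^2)$, and replace $K$ by the projection of $K+\eta u$ onto $\mathcal K$. The new error $D'$ satisfies
$$|D'|_2^2\le(1-\eta\mu/2)\,|D|_2^2+12\eta\xi^2/\mu.$$
With $\xi=\mu\nu/10$, a phase of $\lceil4/(\eta\mu)\rceil$ steps therefore reduces the bound on $|D|_2$ from $2\nu$ to $\nu$.

Start from $K=0$, where $|D|_2\le g\sqrt n$, and halve $\nu$ until $\nu\le\epsilon$. Allow the $j$-th phase from the end to fail with probability $\delta2^{-j}$. By Lemma 7.1 it uses $Cn^{O(k)}4^{-j}\epsilon^{-2}\log(2^j/\delta)$ copies. Summing over $j\ge1$ gives both bounds. ∎

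### 7.2 Power-law interactions

Suppose that the qubits occupy known distinct points of $\mathbb Z^d$, with the $\ell_\infty$ distance, and that for some known $\sigma>0$,
$$\sum_{P\ni j}|H_P|\,(1+\operatorname{diam}P)^\sigma\le g\qquad\text{for every qubit }j.\tag{12}$$
This covers two-body couplings that decay with any power of the distance larger than $d$. Constants may now depend on $d$ and $\sigma$.

**Theorem 7.3.** Under (12), a quantum algorithm estimates every coefficient of $H$ to within $\epsilon$, with probability at least $1-\delta$. It uses $\epsilon^{-C}\log(n/\delta)$ copies and time $n\,\epsilon^{-C}\log(n/\delta)$.

*Proof.* Use the parameters (7) for an accuracy $\epsilon'$ chosen below. Fix $q$, and let $\Lambda$ be the ball of integer radius $\lambda$ around it. Let $\mathcal K'$ consist of the Hamiltonians in $\mathcal K$ that act within $\Lambda$ and satisfy (12). Let $H'$ be the sum of the terms of $H$ inside $\Lambda$.

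Put $a_j=(1+\operatorname{dist}(j,q))^\sigma$. For $j,l\in P$ we have $a_j\le a_l(1+\operatorname{diam}P)^\sigma$. Multiply inequality (13) of the appendix, for $S=\{j\}$, by $a_j$ and sum over $j$. For $K\in\mathcal K'$ and $A$ on $q$, Grönwall's inequality gives
$$\sum_la_l\|\Delta_l\alpha_t(A)\|\le e^{v|t|}.$$
If $P\ni l$ is not contained in $\Lambda$, then $a_l(1+\operatorname{diam}P)^\sigma\ge\lambda^\sigma$. With (2) this yields $\|[H-H',\alpha_t(A)]\|\le2g\lambda^{-\sigma}e^{v|t|}$. Therefore
$$|\ell_{K,A}(H-H')|\le Ce^{2b+vT}\lambda^{-\sigma}\le\tau$$
for some $\lambda\le(1/\epsilon')^{C}$.

Run FitQubit$(q,\mathcal K',Ce^{2b}|\Lambda|^k)$, using Lemma 7.1 to estimate $\ell_{K_r,A}(P)$ to within $\tau/(2g|\Lambda|)$ for each $P$ inside $\Lambda$. Then (11) holds, so the output $\bar K$ has $\mathrm{err}_q(D)\le\epsilon'$, where $D=H-\bar K$. For failure probability $\delta/n$, the run needs $(1/\epsilon')^C\log(n/\delta)$ copies and operations, and it touches only $\Lambda$.

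Color the qubits by their coordinates modulo $2\lambda+1$. Runs of one color act on disjoint balls, so they can share copies without changing the outcome distribution of any single run. There are at most $(2\lambda+1)^d$ colors, and a union bound covers all runs.

It remains to bound the coefficients. Let $x_p$ be the maximum of $\epsilon'$ and of $|D_P|$ over all $P\ni q$ with $|P|\ge p$. Then $x_{k+1}=\epsilon'$. For $P\ni q$ of weight $p$,
$$D_P\,I=\partial_PD-\sum_{R\succeq P,\ R\ne P}D_R\,RP.$$
Splitting the sum at diameter $y\ge1$ gives $x_p\le Cy^{dk}x_{p+1}+2gy^{-\sigma}$. Optimizing over $y$ gives $x_p\le Cx_{p+1}^{\sigma/(dk+\sigma)}$. After $k$ steps we obtain $x_1\le C(\epsilon')^c$, so $\epsilon'=\epsilon^C$ suffices. ∎

## Appendix A: Omitted proofs

**Proof of Lemma 2.1.** *Part 1.* By (2), $\|[V,Y]\|\le2|V|_{\rm loc}\sum_l\|\Delta_lY\|$. This gives the first bound, and reduces the second to bounding $\sum_j\|\Delta_j[V,Y]\|$. If $j\in P$, then $\|\Delta_j[P,Y]\|\le4\sum_{l\in P}\|\Delta_lY\|$. If $j\notin P$, then $\Delta_j[P,Y]=[P,\Delta_jY]$, which has norm at most $2\sum_{l\in P}\|\Delta_l\Delta_jY\|$. Summing over $j$ and $P$, and using $k\ge2$, gives at most $(4k+4)|V|_{\rm loc}\|Y\|_*$.

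*Part 2.* By symmetry assume $t\ge0$. Let $Y(t)=\alpha_t(Y)$. Commutation with a term disjoint from $S$ commutes with $\Delta_S$. In the differential equation for $\Delta_SY(t)$, such terms generate a unitary conjugation and preserve the norm. For the other terms, $\Delta_S[P,Y]=\Delta_{S\cap P}[P,\Delta_{S\setminus P}Y]$. Duhamel's formula and (2) give
$$\|\Delta_SY(t)\|\le\|\Delta_SY\|+2^{k+1}\int_0^t\sum_{P\cap S\ne\emptyset}|K_P|\sum_{l\in P}\|\Delta_{(S\setminus P)\cup\{l\}}Y(s)\|\,ds.\tag{13}$$
Sum over $|S|\le k$. The set $S'=(S\setminus P)\cup\{l\}$ has size at most $k$. Given $S'$, there are at most $k$ choices of $l$, the strings $P\ni l$ have total coefficient at most $g$, and there are at most $2^k$ choices of $S\cap P$. These choices determine $S$. Hence $\|Y(t)\|_*\le\|Y\|_*+v\int_0^t\|Y(s)\|_*\,ds$, and Grönwall's inequality applies.

*Part 3.* Commuting $K$ with a string of weight at most $a'$ produces strings of weight at most $a'+k$, with total coefficient at most $2ga'$. So the term of order $p$ has $|\cdot|_1$ norm at most
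$$\frac{t_0^p}{p!}\prod_{j=0}^{p-1}2g(a+jk)\le(2gkt_0)^p\binom{a+p-1}p\le2^{a-(k+1)p}.\tag{14}$$
Multiplying by $2^{a+pk}$ bounds its $\|\cdot\|_*$ norm. ∎

**Proof of Lemma 3.1.** Part 1 follows from (3), (4) and Lemma 2.1(2).

For part 2, let $F(z)=e^{-z^2}\alpha_z(Q)$. By Lemma 2.1(2,3), $\|F(s\pm it_0)\|_*\le Ce^{-s^2+v|s|}$ for real $s$. We have
$$B=\int\frac{e^{ibz}-e^{-ibz}}{2\pi iz}\,F(z)\,dz.$$
The integrand is entire and has Gaussian decay in horizontal strips, so we may integrate along $\operatorname{Im}z=-t_0$. There the part containing $e^{-ibz}$ has $\|\cdot\|_*$ norm at most $Ce^{-t_0b}$. Move the part containing $e^{ibz}$ to $\operatorname{Im}z=t_0$, where it obeys the same bound. The pole at $0$ contributes $F(0)=Q$. ∎

**Proof of Lemma 3.2.** Put $\zeta=c\tau e^{-2b-vT}$ and $T'=2T+C\log(1/\zeta)$.

*Approximating the evolution.* For $|s|\le T'$, split $\alpha_s$ into $h=\lceil T'/t_0\rceil$ equal steps. Let
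$$W_0=\lceil\log_2(he^{vT'}/\zeta)\rceil,\qquad W_{j+1}=(4k+1)W_j.$$
Starting from $A$, apply in step $j=0,\dots,h-1$ the Taylor series truncated after order $4W_j$. Call the result $Y(s)$.

By Lemma 2.1(3) and induction, the input to step $j$ has weight at most $W_j$ and $|\cdot|_1$ norm at most $2^{W_j}$. Indeed, the step adds at most $4kW_j$ to the weight and multiplies the norm by at most $2^{W_j+1}$. Its truncation error in $\|\cdot\|_*$ is at most $2^{W_j}4^{W_j}2^{-4W_j}\le2^{-W_0}$. The remaining exact evolution enlarges this error by a factor of at most $e^{vT'}$. Thus
$$\|Y(s)-\alpha_s(A)\|_*\le\zeta,\qquad W_h\le(e^{b+T}/\tau)^C.$$

*Approximating the functional.* Let $\tilde B(z)=\int_{-T'}^{T'}G(s-z)Y(s)\,ds$. For $|\operatorname{Re}z|\le T$ and $|\operatorname{Im}z|\le1/2$, the bound (3) and the choice of $T'$ give $\|\tilde B(z)-B(z)\|_*\le3e^b\zeta$. Define $\tilde{\mathcal T}$ like $\mathcal T_{K,A}$, with $\tilde B$ in place of $B$. For $V\in2\mathcal K$, Lemmas 2.1(1) and 3.1(1) give
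$$\|\tilde{\mathcal T}(V)-\mathcal T_{K,A}(V)\|\le Ce^{2b+vT}\zeta\le\tau/2.$$

Only terms of $V$ that overlap a string fail to commute with it. So $\tilde{\mathcal T}(V)$ has weight at most $2W_h+k$ and $|\cdot|_1$ norm at most $Ce^{2b}W_h4^{W_h}$. These bounds hold for all $K\in\mathcal K$ and do not involve $n$. Take $W=3W_h+\lceil C(b+\log(1/\tau))\rceil$. Then $W$-accurate data satisfy
$$|\widehat E(\tilde{\mathcal T}(V))-\operatorname{tr}\rho\,\tilde{\mathcal T}(V)|\le\tau/2.$$
The vector with coordinates $\hat u_P=\operatorname{Re}\widehat E(\tilde{\mathcal T}(P))$ therefore has the required accuracy.

*Sampling.* To sample one Taylor step on a string of weight at most $a$, draw the order $p$ with probability $2^{-p-1}$, and return zero if $p$ exceeds the truncation order. For $l=0,\dots,p-1$, draw a term $R$ overlapping the current string with probability $|K_R|/(g(a+lk))$, returning zero with the leftover probability. Take the commutator with that term and continue.

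Dividing the path's contribution by its probability gives an unbiased estimate of the step. By (14), it is a single string with coefficient at most $2^{a+1}$ in magnitude. Composing the $h$ steps gives an unbiased estimate of $Y(s)$ with coefficient at most $2^{W_h}$.

Finally, draw the three integration variables in $\tilde{\mathcal T}(P)$ from the envelopes (3) and (5), sample the two factors $Y(s)$ and $Y(s')$ independently, and reweight. Applying $\operatorname{Re}\widehat E$ to the resulting strings gives a variable with mean $\hat u_P$ and magnitude at most $Ce^{2b}4^{W_h}3^W\le e^{CW}$. One sample takes time $n^{O(k)}\mathrm{poly}(W)N$. ∎
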